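\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\nc}{\mathrm{nc}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\ecodim}{\operatorname{ecodim}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
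\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}

\begin{document}

\title[Moduli of minimal singularities]{Moduli of minimal singularities in partial desingularization preserving normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture of Belotto da Silva, Bierstone and Ronzon Lavie that admissible blowings-up preserving normal crossings reduce every variety to a finite list of singularities. There are three results. (1) In every dimension $n\geq 10$, there is an affine hypersurface on which any such blow-up sequence leaves singularities with at least $\lfloor n/5\rfloor-1$ moduli. (2) For any functorial partial desingularization, by whatever proper birational morphisms, either the number of moduli or the embedding codimension of the remaining singularities grows linearly with the dimension. (3) In the analytic category, the same alternative holds with no condition on the morphisms. In particular, for $n\geq 19$, no countable class of hypersurface singularities solves Koll\'ar's problem on resolution except for normal crossings, even for divisors in compact K\"ahler manifolds.
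\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
This article concerns the singularities that remain when a complex algebraic or analytic variety $X$ is desingularized without changing its normal crossings locus $X^{\nc}$. Varieties are reduced, but may be reducible. A point is \emph{normal crossings of order $k$}, or $\nc(k)$, if $X$ is given there by $x_1\cdots x_k=0$ in analytic coordinates. A \emph{modification} is a proper birational (or bimeromorphic) morphism, and it \emph{preserves normal crossings} if it is an isomorphism over $X^{\nc}$.

The pinch point $z^2=wx^2$ shows that such a modification cannot always have only normal crossings singularities. Koll\'ar asked for the smallest class of singularities that has to be allowed \cite[Problem 9]{Ko}. A finite list of hypersurface singularities suffices if $\dim X\leq 3$, by work of Bierstone, Lairez and Milman \cite{BM}, \cite{BLM}, and if $\dim X=4$, by work of Belotto da Silva, Bierstone and Ronzon Lavie \cite{BBR}. The latter authors conjectured that, in every dimension, admissible blowings-up preserving normal crossings reduce $X$ to a finite list of \emph{minimal singularities} \cite[Conj.\,1.5]{BBR}.

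In arbitrary dimension, Belotto da Silva and Bierstone reduce the limits of normal crossings points of highest order to \emph{group-circulant} hypersurface singularities \cite[Thm.\,1.7]{BB}. They then use weighted blowings-up to reach a finite list of quotients of normal crossings singularities \cite[Thm.\,1.13, Rmk.\,1.14]{BB}. Stack-theoretic results of this kind have also been obtained by W{\l}odarczyk \cite{Wl} and by Abramovich and Temkin \cite{AT}; see also \cite{BBB}. The quotients need not be hypersurfaces, and these results leave the conjecture open.

We show that the conjecture is false, and that singularities other than hypersurfaces are a necessary feature of the preceding constructions. The obstruction is that certain products of group-circulant singularities have neighbours with continuous moduli, which cannot be removed. We prove this for three classes of morphisms.

\smallskip\noindent
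(1) Composites of admissible blowings-up, as in the conjecture (Theorem \ref{thm:adm}).

\smallskip\noindent
(2) Modifications that are equivariant with respect to a torus (Theorem \ref{thm:equiv}). This covers every functorial algorithm.

\smallskip\noindent
(3) Arbitrary modifications of a suitable compact analytic hypersurface (Theorem \ref{thm:all}).

\smallskip
The statements are given in the subsections following. The local computation on which they all depend is made in Section \ref{sec:int}, and the three theorems are proved in Sections \ref{sec:adm}--\ref{sec:flat}.

\subsection{Moduli of group-circulant singularities}
By an \emph{isomorphism class} in $X$ we mean a set $\{a\in X:(X,a)\cong(X,a_0)\}$, where $(X,a)$ denotes the analytic germ. The isomorphisms are not required to respect an exceptional divisor or any other structure. By Artin approximation, formal or \'etale isomorphism gives the same classes.

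\begin{definition}\label{def:mod}
The \emph{number of moduli} $\md X$ is the largest dimension of a nonempty locally closed complex submanifold of $X$ which meets every isomorphism class in a discrete set. If $X$ has pure dimension, then $\ecodim X$ denotes the supremum of the local embedding dimensions of $X$, minus $\dim X$.
\end{definition}

If $\md X\geq 1$, then $X$ has uncountably many pairwise nonisomorphic singularities. The variety $X$ has only hypersurface singularities if and only if $\ecodim X\leq 1$.

Our examples are built from the circulant polynomial of the Klein four-group \cite[Ex.\,1.10]{BB},
\begin{equation}\label{eq:P}
P(w_1,w_2;x_0,\ldots,x_3):=\prod_{\ep_1,\ep_2=\pm1}\big(x_0+\ep_1w_1^{1/2}x_1+\ep_2w_2^{1/2}x_2+\ep_1\ep_2w_1^{1/2}w_2^{1/2}x_3\big).
\end{equation}
Let
\begin{equation}\label{eq:Y}
Y_m:=\Big\{\prod_{j=1}^m P(w_1,w_2;x_{j0},\ldots,x_{j3})=0\Big\}\subset\IC^{4m+2}.
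\end{equation}
We call $(x_{j0},\ldots,x_{j3})$ the $j$th \emph{block} of variables. The open subset $Y_m^\circ:=Y_m\cap\{w_1w_2\neq0\}$ has only normal crossings.

\begin{example}\label{ex:basic}
Consider the points of $Y_2$ where $w_1=w_2=x_{10}=x_{20}=0$ and the other coordinates are nonzero. It follows from Lemma \ref{lem:modular} and Proposition \ref{prop:int} below that the ratio
\[
\Big(\frac{x_{11}\,x_{22}}{x_{12}\,x_{21}}\Big)^2
\]
is a modulus for the singularities of $Y_2$ at these points. Thus $\md Y_2\geq1$.

There is no such phenomenon for the cyclic circulant singularities $\cp(k)$ and their products, which occur in low dimension. Indeed, $\cp(k)$ is defined by the norm of $x_0+x_1t+\cdots+x_{k-1}t^{k-1}$ from $\IC[t]$ to $\IC[w]$, where $w=t^k$. Multiplication by a polynomial in $t$ with nonzero constant term preserves this hypersurface near $\{w=0\}$, and these multiplications have finitely many orbits on the fibre $\IC[t]/(t^k)$.
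\end{example}

Example \ref{ex:basic} is not yet a counterexample to the conjecture, because we are free to blow up the points in question. The problem is to find moduli after every possible sequence of blowings-up.

\subsection{Admissible blowings-up}
Let $X\subset Z$ be a hypersurface in a smooth variety. Following \cite[Def.\,1.6]{BBR}, a sequence of blowings-up of $Z$ is \emph{admissible} if each centre is smooth and has simple normal crossings (snc) with the exceptional divisor, and the order of the strict transform of $X$ is locally constant on the centre.

Given $m\geq2$, introduce the polynomials
\[
Q(s)=s^m+q_2s^{m-2}+\cdots+q_m,\qquad x_i(s)=\sum_{l=0}^{m-1}x_{il}s^l,\quad i=0,\ldots,3,
\]
with indeterminate coefficients, and set
\begin{equation}\label{eq:f}
f_m:=w_1w_2\prod_{Q(s)=0}P\big((s-1)w_1,\,(s-2)w_2;\,x_0(s),\ldots,x_3(s)\big).
\end{equation}
The product is over the $m$ roots of $Q$, so $f_m$ is a polynomial in the $5m+1$ variables $w_i,\,q_l,\,x_{il}$.

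\begin{theorem}\label{thm:adm}
Let $m\geq2$ and $n\geq5m$. Let $X\subset\IA^{n+1}$ denote the hypersurface $\{f_m=0\}$, and let $\s:X'\to X$ be given by any finite sequence of admissible blowings-up preserving normal crossings. Then
\[
\md X'\geq m-1.
\]
In particular, \cite[Conj.\,1.5]{BBR} is false in every dimension $n\geq10$, even if the list is allowed to be countable.
\end{theorem}

The proof uses only that $\s$ is an isomorphism over the generic point of one $\nc(4m)$ stratum. So the conjecture already fails if we preserve normal crossings of order at most $8$; it holds for order at most $3$, by \cite[Thm.\,1.8]{BBR}.

Bierstone and Milman asked whether admissible blowings-up lead to the same class of singularities as arbitrary modifications \cite[\S1.1]{BM}. For $n\geq10$ they do not, since a finite class suffices for arbitrary modifications \cite{BB}, \cite[\S1.3]{AT}.

\subsection{Equivariant modifications}
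The torus $\IT=(\IC^*)^{m+2}$, with coordinates $(\tau_1,\tau_2,\zeta_1,\ldots,\zeta_m)$, acts on $Y_m$ by
\begin{equation}\label{eq:action}
w_i\mapsto\tau_i^2w_i,\qquad
(x_{j0},x_{j1},x_{j2},x_{j3})\mapsto\zeta_j\Big(x_{j0},\frac{x_{j1}}{\tau_1},\frac{x_{j2}}{\tau_2},\frac{x_{j3}}{\tau_1\tau_2}\Big).
\end{equation}

\begin{theorem}\label{thm:equiv}
Let $\s:Y'\to Y_m$ be a $\IT$-equivariant algebraic or analytic modification which is an isomorphism over $Y_m^\circ$. Then
\[
\md Y'+\ecodim Y'\geq m-2.
\]
\end{theorem}

A construction which commutes with smooth morphisms is equivariant with respect to algebraic group actions \cite[3.9.1]{KoBook}. Therefore, a functorial partial desingularization with a countable list of singularities in dimension $n=4m+1$ must allow embedding codimension at least $(n-9)/4$. For $m\geq4$, the list cannot consist of hypersurfaces.

\subsection{Arbitrary modifications}
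The conjecture of \cite{BBR} and the theorems of \cite{BB} are stated for analytic as well as algebraic varieties. In the analytic category, we can remove every hypothesis on the morphism.

\begin{theorem}\label{thm:all}
Let $m\geq2$ and $n\geq4m+3$. Then there is a hypersurface $X$ in a compact K\"ahler manifold of dimension $n+1$, such that every modification $X'\to X$ preserving normal crossings satisfies
\[
\md X'+\ecodim X'\geq m-2.
\]
In particular, in each dimension $n\geq19$, there is such an $X$ for which every $X'$ with only hypersurface singularities has uncountably many pairwise nonisomorphic singularities.
\end{theorem}

The last assertion applies, for example, to the strict transform of $X$ by any modification of the ambient manifold which has smooth source and preserves the normal crossings locus. The hypersurface $X$ is a flat bundle over a complex torus without subvarieties. We show that every modification of such a bundle is equivariant on a general fibre (Theorem \ref{thm:rigid}).

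\begin{remarks}\label{rem:scope}
(1) As in \cite[\S1.1]{BM}, a list of singularities means a list of isomorphism classes of germs; in \cite{BBR}, likewise, the neighbours of a circulant point are separate items of the list. Our results do not exclude a finite list of normal forms which depend on parameters. They give lower bounds, linear in $n$, for the number of parameters.

\smallskip\noindent
(2) Two questions are not settled here. One is the conjecture in dimensions $5$ to $9$. The other is whether Theorem \ref{thm:all} holds with $X$ algebraic. For algebraic $X$, we treat only morphisms that are equivariant or admissible, and admissibility includes the condition on the order, which is omitted in the definition used in \cite{BB}.

\smallskip\noindent
(3) The use of monodromy of branches as an obstruction is due to Koll\'ar \cite[\S8]{Ko}. The valuation argument at the end of Section \ref{sec:adm} is of the kind used for lower bounds on essential dimension; cf.\ \cite{RY}. Rigidity of nonalgebraic tori under modifications was exploited by Voisin \cite{Vo}, and Lemma \ref{lem:sub} is close to results of Verbitsky on sheaves over generic tori and Hopf manifolds \cite{Ve1}, \cite{Ve2}.
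\end{remarks}

\section{First integrals}\label{sec:int}

\subsection{Modular submanifolds}
A \emph{vector field} on a germ $(X,a)$ is a derivation of $\cO_{X,a}$. Its local flow consists of isomorphisms, so it is tangent to each irreducible component of the germ, and to each irreducible component of the singular locus.

We say that a submanifold $M\subset X$ is \emph{modular} if, for every $a\in M$, no vector field on $(X,a)$ has as its value at $a$ a nonzero vector of $T_aM$.

\begin{lemma}\label{lem:modular}
\begin{enumerate}
\item If $M\neq\emptyset$ is modular, then $\md X\geq\dim M$.
\item If $M$ is modular and $b$ is a point of a manifold $U$, then $M\times\{b\}$ is modular in $X\times U$.
\item Let $T\subset X$ be a nonempty submanifold and $\la:T\to\IC^\mu$ a submersion. Suppose that $d\la(v)=0$ whenever $v\in T_aT$ is the value of a vector field on $(X,a)$. Then $X$ has a modular submanifold of dimension $\mu$.
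\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Ephraim \cite{Ep}, every isomorphism class $I$ is a locally closed submanifold of $X$, and $X$ is locally a product along $I$. Hence every vector of $T_aI$ is the value of a vector field. If $a\in I\cap M$, then $T_aI\cap T_aM=0$, so $a$ is isolated in $I\cap M$. This proves (1). For (2), the $X$-component of a vector field on $X\times U$ restricts to a vector field on $X\times\{b\}$. For (3), take the image of a local section of $\la$.
\end{proof}

\subsection{Products of Klein factors}\label{subsec:klein}
Let $V$ be a polydisk with coordinates $(e_1,e_2,y)$, where $y=(y_1,\ldots,y_d)$. Let $m\geq2$, and let $\be_{j1},\be_{j2},\be_{j3}$, $j=1,\ldots,m$, be holomorphic functions on $V$, none identically zero. In $V\times\IC^m$, with additional coordinates $z_1,\ldots,z_m$, consider
\begin{equation}\label{eq:H}
H=H_1\cup\cdots\cup H_m,\quad H_j=\{P_j=0\},\quad P_j:=P(e_1,e_2;z_j,\be_{j1},\be_{j2},\be_{j3}).
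\end{equation}
Each $H_j$ contains $T:=\{e=z=0\}$.

Write $e_i=t_i^2$, and let $G=\{\pm1\}^2$ act by changing the signs of $t_1,t_2$. Set
\[
B_{j1}=t_1\be_{j1},\quad B_{j2}=t_2\be_{j2},\quad B_{j3}=t_1t_2\be_{j3},\quad b_j=B_{j1}+B_{j2}+B_{j3}.
\]
Then $P_j=\prod_{g\in G}(z_j+gb_j)$. The four factors are distinct, so $P_j$ is reduced.

We order the exponents $\ga\in\IN^2$ by the value of $\ga_1+\sqrt2\,\ga_2$. The \emph{leading term} of a nonzero holomorphic function of $(t,y)$ is the term $\psi(y)t^\ga$ of smallest exponent in its expansion in $t$. The leading exponents of $B_{j1},B_{j2},B_{j3}$ are distinct, because they are distinct mod $2$. Among these three functions, let $B_j'$ and $B_j''$ denote those with the smallest and second smallest leading exponents. Write their leading terms as $\psi_j't^{\ga_j'}$ and $\psi_j''t^{\ga_j''}$, and define
\begin{equation}\label{eq:rho}
\rho_j:=(\psi_j'/\psi_j'')^2,\qquad\de_j:=\ga_j'-\ga_j''\in\IZ^2.
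\end{equation}
Each $\rho_j$ is a meromorphic function on $T$.

\begin{proposition}\label{prop:int}
Let $n_1,\ldots,n_m$ be integers with $\sum n_j\de_j=0$, and let $\la=\prod\rho_j^{n_j}$. Let $a\in T$ be a point where no $\psi_j'$ or $\psi_j''$ vanishes. If $\xi$ is a germ at $a$ of a vector field on $V\times\IC^m$ which is tangent to $H$, and $v:=\xi(a)\in T_aT$, then $d\la(v)=0$.
\end{proposition}

The vector field $\xi$ need not be tangent to $\{e_1e_2=0\}$. The first two steps of the proof replace it by vector fields that are.

\begin{proof}
Since $\xi$ is tangent to every component of $H$, we have $\xi(P_j)\in(P_j)$ for each $j$.

\smallskip\noindent
\emph{Step 1. The function $\xi(e_i)$ vanishes on $H_j\cap\{e_i=0\}$, for all $i,j$.}
Say $i=1$. The restriction of $P_j$ to $\{e_1=0\}$ is the square $(z_j^2-e_2\be_{j2}^2)^2$. Therefore, along an irreducible component $\Sigma$ of $H_j\cap\{e_1=0\}$, we have $dP_j=c\,de_1$ for some function $c$, and $c\,\xi(e_1)=\xi(P_j)=0$ on $\Sigma$. If $c$ is not identically zero on $\Sigma$, the assertion follows. Otherwise $\Sigma$, which has codimension one in $H_j$, is a component of the singular locus of $H_j$. Then $\xi$ is tangent to $\Sigma$, so again $\xi(e_1)=0$ on $\Sigma$.

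\smallskip\noindent
\emph{Step 2. Averaging over the other factors.}
For a germ $h(e,y,z)$ at $a$, define
\[
A_lh:=\frac14\sum_{g\in G}h|_{z_l=-gb_l},\qquad l=1,\ldots,m.
\]
This makes sense because $b_l$ vanishes when $t=0$. The sum is $G$-invariant, so it is a holomorphic function of $(e,y,z)$, independent of $z_l$. The operators $A_l$ commute, $A_l$ is linear over the functions independent of $z_l$, and $(A_lh)(a)=h(a)$. By Step 1, $A_l\xi(e_i)$ is divisible by $e_i$.

For each $j$, define a vector field $\xi_j$ in the variables $(e,y,z_j)$ by
\[
\xi_j(h):=\Big(\prod_{l\neq j}A_l\Big)\xi(h),\qquad h=h(e,y,z_j).
\]
Then $\xi_j(P_j)\in(P_j)$, and $\xi_j$ has value $v$ at $a$. Since $m\geq2$, at least one average is taken, so $\xi_j(e_i)=k_{ji}e_i$ with $k_{ji}$ holomorphic. Moreover,
\[
e_i\,A_jk_{ji}=A_1\cdots A_m\,\xi(e_i)
\]
is independent of $j$. Hence $\kappa:=(k_{j1}(a),k_{j2}(a))\in\IC^2$ is independent of $j$.

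\smallskip\noindent
\emph{Step 3. Comparison of leading terms.}
Fix $j$. The vector field $\xi_j$ lifts to a $G$-invariant vector field in $(t,y,z_j)$, with $\xi_j(t_i)=\frac12k_{ji}t_i$. The lifting is tangent to each factor of $P_j$:
\[
\xi_j(z_j+gb_j)=\al_g\cdot(z_j+gb_j),\qquad g\in G.
\]
By invariance, $\al_g=g\al_1$. Since $G$ fixes $a$, the number $\al:=\al_g(a)$ is independent of $g$. Subtract the equation for $g=1$ from that for $g\neq1$, and substitute $z_j=-b_j$. We get
\begin{equation}\label{eq:diff}
\xi'(gb_j-b_j)=\al_g'\cdot(gb_j-b_j).
\end{equation}
Here $\al_g'$ and $\xi'$ are obtained by this substitution from $\al_g$ and from the $(t,y)$-components of $\xi_j$, respectively. In particular, $\xi'(t_i)$ is divisible by $t_i$.

Let $\psi t^\ga$ be the leading term of $gb_j-b_j$. No other term contributes to the coefficient of $t^\ga$ on either side of \eqref{eq:diff}. Evaluating this coefficient at $a$ gives
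\begin{equation}\label{eq:lead}
d\psi(v)+\tfrac12\langle\kappa,\ga\rangle\,\psi(a)=\al\,\psi(a).
\end{equation}
The three functions $gb_j-b_j$, $g\neq1$, are $-2$ times the three sums of two of $B_{j1},B_{j2},B_{j3}$. So their leading terms include $-2\psi_j't^{\ga_j'}$ and $-2\psi_j''t^{\ga_j''}$. Applying \eqref{eq:lead} to both and eliminating $\al$, we obtain
\[
\frac{d\rho_j(v)}{\rho_j(a)}=-\langle\kappa,\de_j\rangle.
\]
Since $\kappa$ is the same for all $j$, we conclude that $d\la(v)/\la(a)=-\langle\kappa,\sum n_j\de_j\rangle=0$.
\end{proof}

\section{Admissible blowings-up}\label{sec:adm}

In this section, we prove Theorem \ref{thm:adm}. We follow a valuation through the blow-up sequence to find points where $X'$ has the form \eqref{eq:H}. The blowings-up can change the functions $\be_{ji}$ in complicated ways, and the main issue is to show that the first integrals of Proposition \ref{prop:int} remain independent. This is the purpose of the factors $s-1$ and $s-2$ in \eqref{eq:f}.

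\subsection{Splitting the blocks}
Consider the affine space of the variables $q_2,\ldots,q_m$ together with the $n-5m$ variables that do not occur in $f_m$. Let $U$ be the open subset where the roots of $Q$ are distinct and different from $1$ and $2$. Ordering the roots $s_1,\ldots,s_m$ gives an \'etale covering $\widetilde U\to U$ with group the symmetric group $\fS_m$. Since $\sum s_j=0$, the function field of $\widetilde U$ is
\[
K=K_0(s_1,\ldots,s_{m-1}),
\]
where $K_0$ is generated over $\IC$ by the $n-5m$ additional variables.

We pull back $X$ and the entire blow-up sequence to $\widetilde U$, without changing notation. This preserves admissibility and introduces no new analytic germs. The group $\fS_m$ acts on the resulting sequence, preserving the exceptional divisor of each blowing-up.

The functions $z_j:=x_0(s_j)$ and $x_i(s_j)$, where $i=1,2,3$ and $j=1,\ldots,m$, are linear coordinates on the $x$-space. So the ambient variety is now $Z=V\times\IA^m$, where $V=\{z=0\}$. Put
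\[
u_1(s)=s-1,\quad u_2(s)=s-2,\quad u_3=u_1u_2,\quad w_3=w_1w_2.
\]
Then $X$ is the union of the hypersurfaces $W_i=\{w_i=0\}$, $i=1,2$, and $X_j=\{F_j=0\}$, $j=1,\ldots,m$, where
\[
F_j=P\big(u_1(s_j)w_1,\,u_2(s_j)w_2;\,z_j,x_1(s_j),x_2(s_j),x_3(s_j)\big).
\]
Each $F_j$ is a monic quartic in $z_j$ with no cubic term.

Let $S=\{x=0\}\subset V$. Then $X$ is $\nc(4m)$ on $S\cap\{w_1w_2\neq0\}$, and each $X_j$ has order $4$ along $S$. Write the blow-up sequence as $Z=Z_0\leftarrow Z_1\leftarrow\cdots\leftarrow Z'$, and let $S_l\subset V_l\subset Z_l$ denote the strict transforms of $S\subset V$. No centre contains $S_l$. Indeed, the first one to do so would coincide with $S$ near the generic point of $S$, by the condition on the order, and then $\s$ would have positive-dimensional fibres over normal crossings points.

Let $\nu$ be the monomial valuation of $\IC(S)=K(w_1,w_2)$ which is trivial on $K$ and satisfies $\nu(w_1)=1$, $\nu(w_2)=\sqrt2$. Its residue field is $K$, and its value group is freely generated by $\nu(w_1),\nu(w_2)$. Since $S_l\to S$ is proper and birational, $\nu$ has a centre $\eta_l\in S_l$. This is a scheme-theoretic point, fixed by $\fS_m$. Its local ring in $V_l$ contains $K$ and has residue field $K$.

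\subsection{The form of the strict transform}

\begin{lemma}\label{lem:form}
For each $l$, the variety $V_l$ is smooth at $\eta_l$, and there is a nonzero $h\in\IC(V)$ with the following properties.
\begin{enumerate}
\item The projection $Z\to V$ and the functions $z_j/h$ define a birational map $Z_l\dashrightarrow V_l\times\IA^m$ which is a local isomorphism at $\eta_l$.
\item At $\eta_l$, the strict transform of $X_j$ is defined by $F_j/h^4$, which is a monic quartic in $z_j/h$ with coefficients in $\cO_{V_l,\eta_l}$.
\item Those exceptional divisors and strict transforms of $W_1,W_2$ which contain $\eta_l$ are defined by distinct members of a regular system of parameters of $\cO_{V_l,\eta_l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $l=0$, take $h=1$. Assume the assertion for $l$, and let $C$ be the next centre. We can suppose that $\eta_l\in C$, and we work near $\eta_l$.

The order of the strict transform of $X$ is the sum of the orders of the strict transforms of the $W_i$ and $X_j$. Each summand is upper semicontinuous and the sum is constant on $C$, so each summand is constant on $C$. Hence $C$ lies in every strict transform of $W_1,W_2$ that contains $\eta_l$. Also, $F_j/h^4$ has order $4$ at $\eta_l\in S_l$, and therefore on $C$. Its third derivative with respect to $z_j/h$ is $24z_j/h$. It follows that $C\subset V_l$. Since $C$ does not contain $S_l$, we have $C\neq V_l$.

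Consider the parameters in (3). Those that vanish on $C$ have independent differentials, so they can be completed to a minimal set of generators of the ideal of $C$ in $V_l$. The others define exceptional divisors, so they restrict to part of a regular system of parameters on $C$, by admissibility. Thus $C$ is snc in $V_l$ with all the divisors in (3).

Now $V_{l+1}$ is the blowing-up of $V_l$ along $C$, and it contains $\eta_{l+1}$. Choose one of the preceding generators, $e\in\cO_{V_l,\eta_l}$, which generates the pullback of the ideal of $C$ at $\eta_{l+1}$. The $e$-chart of $Z_{l+1}$ is the product of the $e$-chart of $V_{l+1}$ with $\IA^m$, where $\IA^m$ has coordinates $z_j/(he)$. The strict transform of $X_j$ is given in this chart by $F_j/(he)^4$. So (1)--(3) hold for $l+1$, with $he$ in place of $h$.
\end{proof}

We apply the lemma at the end of the sequence, and write $S'\subset V'$ and $\eta$ for the corresponding objects. Let $e_1,\ldots,e_r$ be the parameters in (3). Then
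\[
w_i=\text{unit}\cdot e_1^{a_{i1}}\cdots e_r^{a_{ir}}\quad\text{in }\cO_{V',\eta},\qquad i=1,2.
\]
No $e_l$ vanishes identically on $S'$, so $\nu(w_i)=\sum_la_{il}\,\nu(e_l|_{S'})$. Each $\nu(e_l|_{S'})$ is an integer combination of $\nu(w_1)$ and $\nu(w_2)$. Therefore the $2\times r$ matrix $(a_{il})$ has a right inverse over $\IZ$, and so has rank $2$ mod $2$. After renumbering, we can assume that
\begin{equation}\label{eq:odd}
a_{11}a_{22}-a_{12}a_{21}\ \text{ is odd}.
\end{equation}
Let $T$ be the irreducible component of $\{e_1=e_2=0\}\subset V'$ through $\eta$. It is smooth at $\eta$.

The roots of $F_j/h^4$ are signed sums of the three algebraic functions $B_{j1},B_{j2},B_{j3}$, where
\begin{equation}\label{eq:Bsq}
B_{ji}^2=u_i(s_j)\,w_i\,x_i(s_j)^2/h^2\in\IC(V),\qquad i=1,2,3.
\end{equation}
Conversely, each $B_{ji}$ is a linear combination of the roots. It is therefore integral over $\cO_{V',\eta}$, and $B_{ji}^2\in\cO_{V',\eta}$.

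Near a general closed point of $T$, the functions $u_i(s_j)$ and $e_3,\ldots,e_r$ are units, and every unit has a holomorphic square root. By \eqref{eq:odd}, the three functions \eqref{eq:Bsq} are there equal to $e_1$, $e_2$ and $e_1e_2$, in some order, times squares of nonzero meromorphic functions. The latter are holomorphic, because the $B_{ji}^2$ are holomorphic and $e_1e_2$ is reduced. Thus, near a general point of $T$, the strict transform of $X_1\cup\cdots\cup X_m$ has the form \eqref{eq:H}. It is a union of components of $X'$, so Proposition \ref{prop:int} applies to every vector field on $X'$ at such a point.

\subsection{Independence of the first integrals}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
Let $\om$ be the monomial valuation of $\IC(V)$ at the generic point of $T$, with $\om(e_1)=1$ and $\om(e_2)=\sqrt2$. It is trivial on $K$, and has residue field $\IC(T)$. If $B_{ji}$ has leading term $\psi t^\ga$, then $\om(B_{ji}^2)=\ga_1+\sqrt2\,\ga_2$.

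The group $\fS_m$ acts on $\cO_{V',\eta}$ and preserves each divisor $\{e_l=0\}$. So it preserves $\om$. By \eqref{eq:Bsq}, it permutes the ratios $B_{ji}^2/B_{ji'}^2$, $j=1,\ldots,m$, transitively, for fixed $i,i'$. It follows that $B_j'=B_{ji'}$ and $B_j''=B_{ji''}$, up to sign, with indices $i',i''$ independent of $j$, and that $\de_1=\cdots=\de_m$. Proposition \ref{prop:int} therefore applies to the functions
\[
\la_j:=\rho_j/\rho_m,\qquad j=1,\ldots,m-1.
\]

Set $u=u_{i'}/u_{i''}$. The function $\la_j$ is the residue with respect to $\om$ of
\[
\Big(\frac{B_j'\,B_m''}{B_j''\,B_m'}\Big)^2=\frac{u(s_j)}{u(s_m)}\,\Big(\frac{x_{i'}(s_j)\,x_{i''}(s_m)}{x_{i''}(s_j)\,x_{i'}(s_m)}\Big)^2.
\]
Since $\om$ vanishes on the left-hand side and on $K^*$, it also vanishes on the last expression in parentheses. Hence
\begin{equation}\label{eq:square}
\la_j=\frac{u(s_j)}{u(s_m)}\,\varphi_j^2,\qquad\text{where }\varphi_j\in\IC(T)^*.
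\end{equation}

The rational function $u$ has a simple zero or pole at some $c\in\{1,2\}$, and no zeros or poles in $\IC\setminus\{1,2\}$. The local ring $\cO_{T,\eta}$ is regular and contains its residue field $K$, so its completion is a power series ring $K[[y_1,\ldots,y_p]]$. Thus $\IC(T)$ embeds in the field of iterated Laurent series
\[
K_0(\!(s_1-c)\!)\cdots(\!(s_{m-1}-c)\!)(\!(y_1)\!)\cdots(\!(y_p)\!).
\]
Let $\theta$ denote the lexicographic valuation of this field, with values in $\IZ^{m-1+p}$. For $j<m$, $\theta(u(s_j))$ is plus or minus the $j$th basis vector. On the other hand, $\theta(u(s_m))=0$, because $s_m=-(m-1)c\notin\{1,2\}$ when $s_1=\cdots=s_{m-1}=c$.

By \eqref{eq:square}, the vectors $\theta(\la_1),\ldots,\theta(\la_{m-1})$ are linearly independent mod $2$, and therefore over $\IZ$. Distinct monomials in the $\la_j$ have distinct values, so the $\la_j$ are algebraically independent over $\IC$. Hence $(\la_1,\ldots,\la_{m-1})$ is a submersion at a general point of $T$. The theorem follows from Proposition \ref{prop:int} and Lemma \ref{lem:modular}.
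\end{proof}

\section{Equivariant modifications}\label{sec:equiv}

Let $\s:Y'\to Y_m$ be as in Theorem \ref{thm:equiv}, and let $c=\ecodim Y'$. Then $c\geq1$, and we can assume that $c<m-2$. We will show that $Y'$ has a modular submanifold of dimension at least $m-c-2$. We identify $Y_m^\circ$ with its inverse image in $Y'$.

\subsection{Homogeneous coordinates at a fixed point}
Let $S^\circ=\{x=0,\ w_1w_2\neq0\}$, and let $\overline S$ be the normalization of the closure of $S^\circ$ in $Y'$. Then $\overline S$ is a normal equivariant modification of the $w$-plane, so it is the toric surface given by a subdivision of the positive quadrant. (In the analytic case, note that its minimal resolution is obtained from $\IC^2$ by blowing up fixed points, and that $\overline S$ is obtained from the latter by contracting invariant curves.) Choose a two-dimensional cone $\Ga$ of the subdivision. Let $S_\Ga$ be the corresponding affine chart, $o\in S_\Ga$ its fixed point, and $p\in Y'$ the image of $o$.

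By averaging over the compact torus $\IT_0\subset\IT$, we can choose a minimal set of generators $g_1,\ldots,g_N$ of the maximal ideal of $\cO_{Y',p}$ consisting of eigenfunctions of $\IT_0$. They embed an invariant neighbourhood $\Omega$ of $p$ as a closed subspace of a ball in $\IC^N$, and
\begin{equation}\label{eq:N}
N\leq4m+1+c.
\end{equation}
Let $D\subset S_\Ga$ be a connected $\IT_0$-invariant neighbourhood of $o$ whose image lies in $\Omega$, and fix a $\IT_0$-orbit in $D\cap S^\circ$. Near this orbit, each $g_l$ extends from $Y_m^\circ$ to a Stein Reinhardt neighbourhood in $(\IC^*)^2\times\IC^{4m}$. After averaging, the extension is an eigenfunction. By \eqref{eq:action}, only finitely many monomials of $\IC[w^{\pm1},x]$ have a given weight. So $g_l$ coincides near the orbit with a $\IT$-homogeneous element
\[
G_l\in\IC[w_1^{\pm1},w_2^{\pm1},x].
\]

Each $G_l$ is homogeneous in every block of variables. If its total degree in $x$ is $0$ or $1$, then it is a constant times a single monomial, because the weights of $x_{j0},\ldots,x_{j3}$ with respect to $(\tau_1,\tau_2)$ are distinct mod $2$. At a point of $S^\circ$, the Zariski tangent space of $Y_m$ is all of $\IC^{4m+2}$, and the differentials $dG_l$ must span its dual. So, up to constant factors, the $G_l$ include at least two monomials in $w$ alone, as well as a monomial
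\[
y_{ji}=w^{a_{ji}}x_{ji},\qquad a_{ji}\in\IZ^2,
\]
for every $j=1,\ldots,m$ and $i=0,\ldots,3$. Fix $4m+2$ such elements. By \eqref{eq:N}, there are at most $c-1$ others.

For each of the others which has positive degree in $x$, discard one block in which it has positive degree. If no block has been discarded, discard an arbitrary one. Let $J$ denote the set of remaining blocks. Then
\[
m-c\leq|J|\leq m-1;
\]
in particular, $|J|\geq3$. Set
\[
L^\circ=\{w_1w_2\neq0,\ x_{ji}=0\text{ for all }i\text{ and all }j\notin J\}\subset Y_m^\circ,
\]
and let $L'$ be the closure of $L^\circ$ in $Y'$. Using the coordinates $y_{ji}$, $j\in J$, we identify $L^\circ$ with the open subset $\{w_1w_2\neq0\}$ of
\[
L:=S_\Ga\times\IC^{4|J|}.
\]

\begin{lemma}\label{lem:Phi}
Near $(o,0)\in L$, the inclusion $L^\circ\subset Y'$ extends to a holomorphic map $\Phi:L\to Y'$ which embeds $\{o\}\times\IC^{4|J|}$. At each nearby point $a$ of the latter, $\Phi$ is the normalization of an irreducible component of $(L',\Phi(a))$.
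\end{lemma}

\begin{proof}
The only $G_l$ which do not vanish identically on $L^\circ$ are the $y_{ji}$, $j\in J$, and certain monomials in $w$. These monomials coincide with the corresponding $g_l$ on the connected set $D\cap S^\circ$. So they are regular on $S_\Ga$, and define the finite map $S_\Ga\to Y'$ near $o$. Therefore $\Phi:=(G_1,\ldots,G_N)$ is holomorphic on $L$, and is the product of this finite map with the identity of $\IC^{4|J|}$.

Near the chosen $\IT_0$-orbit, $\Phi$ is the inclusion of $L^\circ$ in $\Omega$. By the identity theorem, $\Phi$ takes a connected neighbourhood of $D\times\{0\}$ into $\Omega$, and $\s\circ\Phi$ is the natural map $L\to Y_m$ there. Since $L$ is normal and $\Phi$ is finite, and injective on $L^\circ$, the assertion follows.
\end{proof}

\subsection{Lifting vector fields}

\begin{lemma}\label{lem:log}
Let $a\in\{o\}\times\IC^{4|J|}$ be near $(o,0)$. Then every vector field $\xi$ on $(Y',\Phi(a))$ induces a vector field $\xi^*$ on $(L,a)$, and the functions $\xi^*(w_i)/w_i$, $i=1,2$, are holomorphic.
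\end{lemma}

\begin{proof}
Locally in $Y_m^\circ$, the set $L^\circ$ is an intersection of normal crossings branches. So $\xi$ is tangent to $L'$ and to each of its local components. By Lemma \ref{lem:Phi} and Seidenberg's theorem that derivations lift to the normalization \cite{Se}, $\xi$ induces a vector field $\xi^*$ on $(L,a)$. Since $L$ is normal, it remains to show that $\xi^*$ is tangent to each component of $L\setminus L^\circ$.

Suppose that $\xi^*$ is transverse to such a component at a general point $b$. Let $\phi(t)$, for $t\in\IC$ small, be the integral curve with $\phi(0)=b$. The flow of $\xi$ identifies the germ of $Y'$ at $\Phi(\phi(t))$ with the germ at $\Phi(b)$. Hence the local branches of $Y_m^\circ$ have trivial monodromy along the image of a small circle $|t|=\ep$.

Along this circle, $w_1$ and $w_2$ have winding numbers $n_1$ and $n_2$, where $(n_1,n_2)$ is the primitive vector on an edge of $\Ga$. These integers are not both even. So the four branches belonging to a discarded block, all of which contain $L^\circ$, are permuted nontrivially. This is a contradiction.
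\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Let $\chi_0,\ldots,\chi_3$ denote the vectors $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$. On $L^\circ$, the four branches belonging to a block $j\in J$ are defined by the conjugates of
\begin{equation}\label{eq:branch}
\sum_{i=0}^3w^{\chi_i/2-a_{ji}}\,y_{ji}.
\end{equation}
Choose a unimodular two-dimensional cone $\Ga'\subset\Ga$ such that, for each $j\in J$, one of the four linear forms $\chi_i/2-a_{ji}$ is minimal on all of $\Ga'$. Let $e_1,e_2$ be the monomial coordinates of $S_{\Ga'}=\IC^2$. The toric morphism $S_{\Ga'}\to S_\Ga$ takes $0$ to $o$. Write $e_i=t_i^2$, and let $z_j$ denote the variable $y_{ji}$ corresponding to the minimal form.

After division by a monomial, \eqref{eq:branch} becomes $z_j$ plus three terms $t^\ga y_{ji}$ with $\ga\in\IN^2$. Since $\Ga'$ is unimodular, the three exponents $\ga$ represent the three nonzero classes mod $2$. So the closure in $S_{\Ga'}\times\IC^{4|J|}$ of the union of these branches, $j\in J$, is a hypersurface $H$ of the form \eqref{eq:H}. The remaining variables $y_{ji}$ are coordinates on $T=\{e=z=0\}$, and $\rho_j$ is the square of the ratio of two such coordinates from the $j$th block.

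The vectors $\de_j\in\IZ^2$, $j\in J$, satisfy at least $|J|-2$ independent linear relations. The corresponding monomials in the $\rho_j$ define a submersion $\la$ to $\IC^{|J|-2}$, on the complement of the coordinate hyperplanes in $T$.

By Lemma \ref{lem:Phi}, a neighbourhood of the origin in $T$ is embedded in $Y'$. Let $\xi$ be a vector field on $Y'$ at a point of this neighbourhood outside the coordinate hyperplanes, with value $v$ tangent to $T$. The $e_i$ are Laurent monomials in $w_1,w_2$, so the $\xi^*(e_i)/e_i$ are holomorphic, by Lemma \ref{lem:log}. Thus $\xi^*$ lifts to $S_{\Ga'}\times\IC^{4|J|}$, again with value $v$. The lifting is tangent to $H$, because $\xi$ is tangent to every branch of $Y_m^\circ$. By Proposition \ref{prop:int}, $d\la(v)=0$. Lemma \ref{lem:modular} now provides a modular submanifold of $Y'$ of dimension $|J|-2\geq m-c-2$.
\end{proof}

\section{Modifications of flat bundles}\label{sec:flat}

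In this section, we deduce Theorem \ref{thm:all} from the proof of Theorem \ref{thm:equiv}.

\subsection{Flat bundles over a general torus}
Let $d\geq2$, and let $B=\IC^d/\Lambda$ be a complex torus with no proper analytic subsets of positive dimension. A very general torus has this property \cite[\S10]{Ue}, \cite[\S3]{Ve1}. Let $\IT$ be an algebraic torus, and fix a homomorphism from $\Lambda$ to the compact torus $\IT_0\subset\IT$ with dense image. For any space or representation $F$ of $\IT$, write
\[
[F]:=(F\times\IC^d)/\Lambda\longrightarrow B
\]
for the associated flat bundle. An invariant ideal sheaf $I$ on $F$ determines an ideal sheaf $[I]$ on $[F]$. The abelian Lie algebra $\fg=\Lie\IT\oplus\IC^d$ acts on $[F]$ by vector fields.

Call an open subset $B^\circ\subset B$ \emph{large} if its complement is countable. A large open set is connected. Meromorphic sections of line bundles on $B$ extend from $B^\circ$ to $B$, and so do analytic subsets of pure positive dimension. Indeed, the set of points across which extension fails is closed and countable. If nonempty, it would have an isolated point, contrary to the theorem of Levi or of Remmert and Stein. There are two consequences.
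\begin{enumerate}
\item[(a)] A proper analytic subset of $B^\circ$ is discrete, so its complement is again large.
\item[(b)] Let $\IC_\chi$ be the representation given by a character $\chi$ of $\IT$. If $[\IC_\chi]$ has a nonzero meromorphic section over $B^\circ$, then $\chi$ is trivial and the section is constant.
\end{enumerate}
For (b), the extension to $B$ has no poles. It lifts to a bounded holomorphic function on $\IC^d$, which is constant. So $\chi$ is trivial on the image of $\Lambda$, and hence on $\IT$.

In what follows, \emph{shrinking} $B^\circ$ means replacing it by a smaller large open set.

\begin{lemma}\label{lem:sub}
\begin{enumerate}
\item Let $W$ be a finite-dimensional representation of $\IT$. After shrinking $B^\circ$, any given coherent subsheaf of $[W]|_{B^\circ}$ is of the form $[W']$, for an invariant subspace $W'\subset W$.
\item Let $F$ be a projective $\IT$-variety with a linearized ample line bundle $\cO(1)$. After shrinking $B^\circ$, any given coherent ideal $\cI$ on $[F]|_{B^\circ}$ is of the form $[I]$, for an invariant ideal $I$.
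\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (a), we can assume that the subsheaf is a subbundle. Take its Pl\"ucker coordinates with respect to a basis of eigenvectors of $W$. The ratio of two coordinates that are not identically zero is a meromorphic section of some $[\IC_\chi]$. By (b), the two have the same weight and their ratio is constant. So the subbundle is given by a constant $\IT$-fixed point of the Grassmannian.

(2) Fix a point of $B^\circ$. For $k$ large, the direct image of $\cI(k)$ generates $\cI(k)$ over a neighbourhood of this point, and therefore outside a proper analytic subset of $B^\circ$. This direct image is a coherent subsheaf of $[H^0(F,\cO(k))]$. The assertion follows from (a) and (1).
\end{proof}

\subsection{Every modification is generically equivariant}
We use two classical results. The first is Hironaka's Chow lemma \cite{Hi}: every modification of a reduced compact complex space is dominated by a finite composite of blowings-up with nowhere dense centres. The second is the following part of Grauert's comparison theorem \cite[Ch.\,III, \S3]{BS}: if $\pi:X''\to X'$ is proper and $a\in X'$, then for every $k$ there is $l$ such that
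\begin{equation}\label{eq:grauert}
\pi_*(\fm_a^l\,\cO_{X''})_a\subset\fm_a^k\,(\pi_*\cO_{X''})_a.
\end{equation}

\begin{theorem}\label{thm:rigid}
Let $F$ be a projective $\IT$-variety with a linearized ample line bundle, and let $\s:X'\to[F]$ be any modification. Then there are a nonempty open set $U\subset B$ and a $\IT$-equivariant modification $F'\to F$ such that, over $U$, $\s$ is isomorphic to $F'\times U\to F\times U$.
\end{theorem}

\begin{proof}
By the Chow lemma, there is a modification $\pi:X''\to X'$ such that $\s\circ\pi$ is a finite composite of blowings-up. Applying Lemma \ref{lem:sub}(2) to the successive centres, we see that $X''=[F'']$ over a large open set $B^\circ$, where $F''\to F$ is a composite of blowings-up of invariant ideals. From now on we work over $B^\circ$.

Let $\xi\in\fg$. Then $\xi$ is a vector field on $X''$, so it acts on the coherent sheaf $\pi_*\cO_{X''}$. We claim that, after shrinking $B^\circ$, it preserves the subsheaf $\cO_{X'}$.

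Set $\cQ=\pi_*\cO_{X''}/\cO_{X'}$. Then $\xi$ induces a derivation $\cO_{X'}\to\cQ$, whose support $\cN$ is a closed analytic subset of $X'$. After shrinking $B^\circ$, we have $\pi^{-1}(\cN)=[N]$, where $N\subset F''$ is closed and invariant. Suppose that $N\neq\emptyset$. By Borel's theorem, $N$ contains a $\IT$-fixed point. This point defines a section of $X''$ over $B^\circ$, whose image under $\pi$ is a section $C\subset\cN$ of $X'$. Let $\cI_C$ be the ideal of $C$. After shrinking $B^\circ$ again, $\cI_C\,\cO_{X''}=[I]$, for an invariant ideal $I$ on $F''$.

For each $l$, the direct image on $B^\circ$ of $\cO_{X''}/[I^l]$ is the flat bundle $[W_l]$, where $W_l=H^0(F'',\cO_{F''}/I^l)$. The direct image of $\cO_{X'}/\cI_C^l$ maps onto a coherent subsheaf of $[W_l]$. By Lemma \ref{lem:sub}(1), outside a countable set this subsheaf is associated to an invariant subspace of $W_l$, and is therefore preserved by $\xi$.

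Choose a point of $B^\circ$ outside these countable sets, for all $l$, and let $a\in C$ be the point over it. Let $h\in\cO_{X',a}$. Then, for every $l$, there is $h_l\in\cO_{X',a}$ such that
\[
\xi(h)-h_l\in\pi_*(\cI_C^l\,\cO_{X''})_a\subset\pi_*(\fm_a^l\,\cO_{X''})_a.
\]
By \eqref{eq:grauert}, the class of $\xi(h)$ lies in $\bigcap_k\fm_a^k\cQ_a$, which is zero by Krull's theorem. So $a\notin\cN$, contradicting $C\subset\cN$. This proves the claim.

Apply the claim to a basis of $\fg$. We find that $\fg$ acts on $X'$ over a large open set, compatibly with $\s$. Since $X'\to B$ is proper, the flows of the summand $\IC^d$ trivialize $\s$ over a small open set $U$. Let $F'\to F$ be the induced map of fibres; it is a modification because $F'\times U\to F\times U$ is. The action of $\Lie\IT$ on the compact space $F'$ integrates to a holomorphic action of the additive group $\Lie\IT$. This action factors through $\IT$, because it does so on a dense open subset.
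\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $d=n-4m-1\geq2$, and let $\IT$ act on $\IC^{4m+2}\subset\IP^{4m+2}$ by \eqref{eq:action}. Let $F$ be the closure of $Y_m$ in $\IP^{4m+2}$, and set
\[
X=[F]\subset Z=[\IP^{4m+2}].
\]
Then $Z$ is the projectivization of a vector bundle on $B$, so it is a compact K\"ahler manifold, and $X$ is a hypersurface of dimension $n$ in $Z$. The normal crossings locus of $X$ contains $[Y_m^\circ]$.

Let $X'\to X$ be a modification preserving normal crossings. By Theorem \ref{thm:rigid}, $X'$ has an open subset isomorphic to $Y'\times U$, where $Y'\to Y_m$ is an equivariant modification which is an isomorphism over $Y_m^\circ$. Let $c=\ecodim Y'$, so that $c\leq\ecodim X'$. If $c\geq m-2$, there is nothing to prove. Otherwise, Section \ref{sec:equiv} provides a modular submanifold of $Y'$ of dimension at least $m-c-2$, and $\md X'\geq m-c-2$ by Lemma \ref{lem:modular}. The last assertion of the theorem is the case $m=4$.
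\end{proof}

\end{document}
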